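# An energy identity for internal DLA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exact identity, valid on every network, that compares internal DLA with the divisible sandpile. It gives a quantitative shape theorem on all sparse finite graphs, including uniform planar maps. We use it to show that internal DLA on spanning-tree-weighted planar maps converges to Liouville quantum gravity harmonic balls, and that its fluctuations there and on mated-CRT maps are Gaussian. On $\mathbb Z^2$ we show that the first $n$ particles deviate from the growing circle by $\frac1{4\pi}\log n+O(1)$ in mean square. This establishes, with its constant, the roughness law predicted by Meakin and Deutch in 1986.

## 1. Introduction

### 1.1 The two models

Let $V$ be a finite connected graph with conductances $c_{xy}$ and a source $o$. Write
$$Lf(x)=\sum_y c_{xy}(f(x)-f(y)),\qquad \langle f,g\rangle=\sum_x f(x)g(x),\qquad \mathcal E(f)=\langle f,Lf\rangle .$$
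For $\nu$ of total mass zero, put $\|\nu\|^2=\langle\nu,L^{-1}\nu\rangle$. Then $|\langle f,\nu\rangle|\le\mathcal E(f)^{1/2}\|\nu\|$, and $R(x,y)=\|\delta_x-\delta_y\|^2$ is the effective resistance.

Each vertex has a capacity $m(x)\in\{1,2,\dots\}$; the standard model has $m\equiv1$. We allow one vertex $\partial\ne o$ of infinite capacity, the *sink*, with the convention $0\cdot\infty=0$.

In **internal DLA** (IDLA), particles leave $o$ one at a time and jump at rates $c_{xy}$. Particle $i$ settles at the first vertex $Y_i$ that is not full. Let $\ell_i(x)$ be the time it spends at $x$ before settling, and put
$$a_n=\sum_{i\le n}\delta_{Y_i},\qquad A_n=\{Y_1,\dots,Y_n\},\qquad u_n=\sum_{i\le n}\mathbb E\,\ell_i .$$

The **divisible sandpile** of mass $t\le\sum m$ is $s_t=t\delta_o-Lv_t$. Here the odometer $v_t$ is the least nonnegative function for which $s_t\le m$ [LP].

### 1.2 Previous results

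Shape theorems for IDLA have been proved one family of graphs at a time, using Green function estimates specific to the family. Examples are $\mathbb Z^d$ [LBG], supercritical percolation clusters [DLYY] and the Sierpinski gasket [CHST]. Gaussian fluctuations are known on lattices [JLS2, Da] and on cylinders [BSY].

On $\mathbb Z^2$ the maximal deviation from a disc is $O(\log n)$ [JLS1] (see also [AG1]), and a lower bound of order $\sqrt{\log n}$ is known [AG2]. Meakin and Deutch [MD] predicted from simulations that the *mean-square* deviation grows logarithmically. The limit theorem of [JLS2] supports this but treats only finitely many Fourier modes at a time.

Bou-Rabee and Gwynne [BG1] proved that IDLA on mated-CRT maps converges to the Liouville quantum gravity (LQG) harmonic balls of [BG2]. They asked for the same result on other random planar maps (their Problem 1), and for the scaling limit of the fluctuations (their Problem 3). Holden [Ho] recently proved an invariance principle, modulo time change, on tree-weighted maps, and lists IDLA on these maps as an open direction. The preprints [O1, O2] treat stationary random walks on spherical FK–Ising and tree-weighted maps.

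### 1.3 New results

**Theorem 1.** *On every network, for every $n\le\sum m$,*
$$\mathbb E\|a_n-s_n\|^2+2\langle u_n,m-s_n\rangle+2\Big(\sum_{j\le n}u_j(o)-\int_0^n v_t(o)\,dt\Big)=\mathbb E\sum_{i\le n}R(o,Y_i).\tag{1}$$
*All three terms on the left are nonnegative.*

**Corollary 2.** *Consider standard IDLA on a graph with $|E|$ edges and diameter $\operatorname{diam}$. Let $W_1$ be the Wasserstein distance for the graph metric. Then*
$$\mathbb E\,W_1(a_n/n,\,s_n/n)\le\sqrt{|E|\operatorname{diam}/n}.$$

So on any sequence of graphs with bounded average degree and growing diameter, a cluster filling a fixed fraction of the graph is deterministic at the scale of the diameter. On a uniform quadrangulation with $k$ faces, distances have order $k^{1/4}$ [CS], while IDLA is within $O(k^{1/8})$ of the sandpile.

**Theorem 3.** *For standard IDLA on $\mathbb Z^2$,*
$$\frac1n\sum_{i\le n}\mathbb E\Big(|Y_i|-\sqrt{i/\pi}\Big)^2=\frac{\log n}{4\pi}+O(1).$$

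For random planar maps we consider three models. Each has a size parameter $N\to\infty$ and an embedding in a surface $K$. We identify vertices with their images when evaluating functions on $K$. The measure $\mu_N=m/N$ on non-sink vertices converges in law to an LQG area measure $\mu$.

* **(T) Tree-weighted maps.** Take a map with simple boundary of length $P$ and a wired spanning tree, with weight $16^{-\#\text{edges}}$. It is Tutte-embedded in the closed unit disc $K$ as in [Ho]. Adjacent vertices have conductance one, $m\equiv1$, and the boundary is the sink. The source is the vertex nearest $0$. Here $N$ is a constant times $P^2$, and $\mu$ is the area measure of the $\sqrt2$-quantum disc.
* **(C) Mated-CRT maps.** Take the map of [BG1] with any $\gamma\in(0,2)$, cell size $1/N$, source $0$ and $m\equiv1$. The cells not contained in $B_{1/2}$ form the sink. We dilate by $2$, so $K$ is again the unit disc.
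* **(F) FK–Ising maps.** Take the critical spherical FK–Ising map with $N/2$ edges, uniformized to the sphere $K$ as in [O1]. Each edge has conductance one, $m=\deg$, and the source is sampled from $\mu_N$. Here $\mu$ is the area measure of the unit-area $\sqrt3$-quantum sphere.

Put $t_*=\infty$ on the disc and $t_*=1$ on the sphere, and let $o\in K$ be the limit of the sources. For $0<t<t_*$ there is a unique $w_t\ge0$, continuous off $o$ and zero on $\partial K$, with
$$-\Delta w_t=t\delta_o-\mu|_{\Lambda_t},\qquad \Lambda_t=\{w_t>0\}.$$
We reprove this in Section 4. Until it reaches $\partial K$, the set $\Lambda_t$ is the LQG harmonic ball of mass $t$, up to a $\mu$-null set. Let $\nu_t$ be $\mu|_{\Lambda_t}$ plus the remaining mass $t-\mu(\Lambda_t)$, placed at a point of $\partial K$. Let $H_tf$ be the harmonic extension of $f$ from $K\setminus\Lambda_t$ into $\Lambda_t$.

On the disc, let $\mathsf G\varphi$ solve $-\Delta f=\varphi\mu$ with zero boundary values. Let $\mathsf G_N\varphi$ solve $Lf=\varphi\mu_N$ off the sink, with $f(\partial)=0$. On the sphere, first subtract the mean of $\varphi$, and take the solutions of mean zero.

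**Theorem 4.** *In each of the three models, every sequence of sizes has a subsequence along which the maps can be coupled with $(\mu,o)$ so that the following hold almost surely, conditionally on the maps. Write $n=\lfloor tN\rfloor$.*

1. *For every $t\in(0,t_*)$, the measures $s_n/N$ and $a_n/N$, restricted to non-sink vertices, converge weakly to $\mu|_{\Lambda_t}$. For $a_n$ the convergence is in probability.*
2. *In (T) and (C), for every compact subset of $\Lambda_t$, all of its vertices are occupied with probability tending to one.*
3. *Multiply all conductances by a suitable $c_N\asymp1$; this does not change the clusters. For $\varphi\in C(K)$ and $t$ in a set of full Lebesgue measure, the variables*
$$N^{-1/2}\langle \mathsf G_N\varphi,\;a_n-s_n\rangle$$
*converge in finite-dimensional distributions to a centered Gaussian family. With $f=\mathsf G\varphi$ and $f'=\mathsf G\varphi'$, its covariance is*
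$$\int\big(H_tf-H_tf(o)\big)\big(H_{t'}f'-H_{t'}f'(o)\big)\,d\nu_{t\wedge t'}.\tag{2}$$

The limit in part 3 is white noise for the LQG measure, swept to the boundary of the harmonic ball and corrected to have total mass zero. The limit laws do not depend on the subsequence. So part 1 gives convergence in law along the full sequence, and so does part 3 at independent random times with densities.

**Scope.** Theorem 4 answers Problem 1 of [BG1] for (T) and (F), and Problem 3, in the topologies stated. Parts 1 and 2 for (C) are due to [BG1]. Unlike [BG1], we do not exclude tentacles of $o(N)$ particles in (T) and (F). For uniform maps, Corollary 2 reduces Problem 1 to the deterministic sandpile, whose limit we do not identify. Case (T) uses the preprint [Ho], and case (F) uses the preprint [O1]. Theorems 1 and 3 and case (C) use neither.

## 2. Proof of the identity

Let $D_t=\{v_t>0\}$. By minimality, $D_t$ is a proper subset of $V$ that avoids the sink and increases with $t$. Also $s_t\ge0$, and $s_t=m$ on $D_t$.

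For a proper subset $B$ avoiding the sink, let $G_B$ be the inverse of $L$ with zero values off $B$, and let $g_B$ be its kernel. The maximum principle gives $v_t\ge G_B(t\delta_o-m)$, with equality for $B=D_t$. So $v_t$ is convex and piecewise affine in $t$. For all but finitely many $t$,
$$\dot v_t=g_{D_t}(o,\cdot),\qquad \dot s_t=\omega_t:=\delta_o-Lg_{D_t}(o,\cdot).\tag{3}$$
Here $\omega_t$ is the exit distribution from $D_t$ of a walk started at $o$.

Let $\mathcal F_i$ be generated by the first $i$ particles, and put $X_i=\delta_o-\delta_{Y_i}$. Dynkin's formula gives
$$\mathbb E[X_i\mid\mathcal F_{i-1}]=L\,\mathbb E[\ell_i\mid\mathcal F_{i-1}].\tag{4}$$
Hence $n\delta_o-Lu_n=\mathbb Ea_n\le m$, and so $u_n\ge v_n$.

**Proof of Theorem 1.** We expand the squared norm of $s_n-a_n=\sum_{i\le n}X_i-Lv_n$. The associated inner product satisfies $(Lf,\nu)=\langle f,\nu\rangle$.

The diagonal terms are $\|X_i\|^2=R(o,Y_i)$.

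Particle $j$ spends time only at full vertices, so $\langle\ell_j,a_{j-1}\rangle=\langle\ell_j,m\rangle$. By (4),
$$\mathbb E\Big(X_j,\sum_{i<j}X_i\Big)=\mathbb E\langle\ell_j,(j-1)\delta_o-a_{j-1}\rangle=(j-1)\mathbb E\ell_j(o)-\mathbb E\langle\ell_j,m\rangle .$$
The sum over $j\le n$ equals $nu_n(o)-\sum_{j\le n}u_j(o)-\langle u_n,m\rangle$.

The mixed term is
$$\mathbb E\Big(\sum_iX_i,Lv_n\Big)=\langle u_n,Lv_n\rangle=nu_n(o)-\langle u_n,s_n\rangle .$$

Finally, $v_t$ vanishes on the support of $\omega_t$, so (3) gives
$$\|Lv_n\|^2=\mathcal E(v_n)=2\int_0^n\langle v_t,\delta_o-\omega_t\rangle\,dt=2\int_0^nv_t(o)\,dt .$$

Combining the four expressions gives (1). The third term of (1) is nonnegative because $u_j\ge v_j\ge v_t$ for $t\le j$. ∎

Write $S_n$ for the right side of (1), and put $b_j=u_j(o)-v_j(o)\ge0$. We have shown that
$$\mathbb E\|a_n-s_n\|^2+2\langle u_n,m-s_n\rangle+2\sum_{j\le n}b_j\le S_n.\tag{5}$$

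**Proof of Corollary 2.** Resistance is at most graph distance, so $S_n\le n\operatorname{diam}$. A $1$-Lipschitz function has energy at most $|E|$. Apply Kantorovich duality and (5). ∎

On an infinite locally finite graph, both models stay in a finite ball up to time $n$. So (1) holds there by exhaustion, with the free resistance and the corresponding norm.

## 3. Two lemmas on general networks

Martingales built from harmonic functions were used for IDLA in [JLS1, JLS2], together with strong bounds on the shape of the cluster. The next lemma needs no such bounds: its error consists of terms controlled by (5).

**Lemma 5.** *Suppose $|Lf|\le m$. Let $h$ be harmonic in $D_n$ and equal to $f$ elsewhere. Put $\xi_i=h(Y_i)-h(o)$ and $\eta_i=\langle\ell_i,Lh\rangle$. Then the $\xi_i+\eta_i$ are martingale differences, and*
$$\mathbb E\Big|\langle f,a_n-s_n\rangle-\sum_{i\le n}\xi_i\Big|+\mathbb E\sum_{i\le n}|\eta_i|\le\langle u_n,m-s_n\rangle+nb_n .$$

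*Proof.* The martingale property is (4). Drop the subscript $n$.

Since $\langle Lh,v\rangle=0$, we have $\langle h,s\rangle=nh(o)$. Thus $\sum_i\xi_i=\langle h,a-s\rangle$. Also $f-h=G_DLf$, so
$$|f-h|\le G_Dm=ng_D(o,\cdot)-v,\qquad -LG_Dm=n\omega-s.\tag{6}$$
On $D$ we have $s-a\ge0$. The first expectation is therefore at most
$$n\langle g_D(o,\cdot),L(u-v)\rangle=n\langle\delta_o-\omega,u-v\rangle=nb-n\langle u,\omega\rangle .$$

Off $D$, both $f-h$ and $G_Dm$ vanish. So (6) gives $|L(f-h)|\le n\omega-s$ there, and hence $|Lh|\le m-s+n\omega$. On $D$ we have $Lh=0$. The second expectation is therefore at most $\langle u,m-s\rangle+n\langle u,\omega\rangle$. ∎

The next lemma is the argument of Lawler, Bramson and Griffeath [LBG].

**Lemma 6.** *If $m\equiv1$ off the sink and $x\in D=D_n$, then*
$$\mathbb P(x\notin A_n)\le2\exp\Big(-\frac{v_n(x)^2}{2n\,g_D(x,x)^2}\Big).$$

*Proof.* Attach an independent walk to each site of $D$. Use it to continue the path of the particle that settles there, if there is one. Let $M_1$ count the continued paths that hit $x$ before first leaving $D$. Let $M_2$ count the attached walks that do so.

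If $x\notin A_n$, then $M_1\le M_2$. Each count is a sum of at most $n$ independent indicators, and $\mathbb EM_1-\mathbb EM_2=v_n(x)/g_D(x,x)$. Apply Hoeffding's inequality to each. ∎

## 4. A general limit theorem

In this section the networks are deterministic. They are mapped into the disc (with a sink) or the sphere (without one, and with $\mu_N$ a probability measure). Assume $\mu_N\to\mu$ weakly, and that the sources $o_N$ converge to an interior point $o$.

We use two notions of convergence.

* $\varphi_N\rightharpoonup\varphi$ means that the $\varphi_N$ are uniformly bounded and $\varphi_N\mu_N\to\varphi\mu$ weakly. Every bounded sequence has such a subsequence.
* $f_N\to f$ means that for every $\varepsilon>0$ some continuous function is within $\varepsilon$ of $f$ in $L^2(\mu+\delta_o)$, and eventually within $\varepsilon$ of $f_N$ in $L^2(\mu_N+\delta_{o_N})$.

Together they imply $\int f_N\varphi_N\,d\mu_N\to\int f\varphi\,d\mu$. Our hypotheses are as follows.

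* **(M1)** $\mu$ has full support, no atoms and no mass on $\partial K$. For bounded $\varphi$, the function $\mathsf G\varphi$ is continuous on $K$.
* **(M2)** For $\mu$-a.e. $x$ there are radii $r_k\to0$ with the following property. The measures $\mu^k=\mu(x+r_k\,\cdot)/\mu(B(x,r_k))$ on the unit disc converge to a measure of full support, and $\mu^k(B(z,\rho))\le C\rho^\beta$ uniformly, for some $\beta>0$.
* **(G)** If $\varphi_N\rightharpoonup\varphi$, then $\mathsf G_N\varphi_N\to\mathsf G\varphi$.
* **(R)** $\int R(o_N,x)\,d\mu_N(x)+R(o_N,\partial)=o(\sqrt N)$. The second term is omitted on the sphere.

By (R), $S_n=o(N^{3/2})$ whenever $n=O(N)$. With $n=\lfloor tN\rfloor$, inequality (5) therefore shows that
$$e_N(t):=N^{-3/2}\big(\langle u_n,m-s_n\rangle+nb_n\big)\longrightarrow0\quad\text{in }L^1_{\rm loc}(dt).\tag{7}$$

**Theorem 7.** *Under these hypotheses, part 1 of Theorem 4 holds. Part 3 holds, with $c_N=1$, on the set of $t$ for which $e_N(t)\to0$, with countably many times removed.*

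*Proof.* **Step 1: limits of the sandpile.** Let $n/N\to t$. Put $w_N=v_n/N$ and $\theta_N=s_n/m$, and pass to a subsequence with $\theta_N\rightharpoonup\theta$. Let $w$ solve $-\Delta w=t\delta_o-\theta\mu$. On the disc we take zero boundary values. On the sphere we normalize by $\int w(1-\theta)\,d\mu=0$, which is possible since $t<1$.

Let $\psi_N\rightharpoonup\psi$, with $\psi_N$ of mean zero in the case of the sphere. Summation by parts and (G) give
$$\int w_N\psi_N\,d\mu_N=\frac nN\mathsf G_N\psi_N(o_N)-\int\theta_N\mathsf G_N\psi_N\,d\mu_N\longrightarrow\int w\psi\,d\mu.\tag{8}$$
Since $w_N(1-\theta_N)=0$, subtracting a multiple of $1-\theta_N$ extends the convergence to $\psi_N$ of any mean.

Taking $\psi_N\ge0$ shows that $w\ge0$. Taking $\psi_N=1-\theta_N$ shows that $\theta=1$ on $\{w>0\}$.

These properties determine $w$. Indeed, let $(w',\theta')$ have them for some $t'\ge t$. Then $w-w'$ is subharmonic where it is positive. That set omits $\partial K$ on the disc, and omits the nonempty zero set of $w$ on the sphere. The maximum principle gives $w\le w'$. So the whole sequence converges, and the limits $w_t$ increase with $t$.

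**Step 2: $\theta=1_{\Lambda_t}$.** This is a density argument in the spirit of [BG2]. By Besicovitch's theorem, $\mu$-a.e. zero $x$ of $w$ satisfies (M2), is a Lebesgue point of $\theta$, and is a point where $\Lambda_t$ has $\mu$-density zero. Fix such an $x$, and put
$$w^k(z)=\frac{w(x+r_kz)}{\mu(B(x,r_k))}.$$
Then $w^k\ge0$, $w^k(0)=0$ and $0\le\Delta w^k\le\mu^k$.

By (M2), the logarithmic potentials of the measures $\Delta w^k$ are uniformly bounded and equicontinuous. Subtracting them from $w^k$ leaves harmonic functions that are bounded below and bounded at $0$. By Harnack's inequality, a subsequence of $w^k$ converges locally uniformly. The limit has Laplacian $\theta(x)\lim\mu^k$.

If $\theta(x)>0$, the limit is positive on some disc. Since $\lim\mu^k$ has full support, this contradicts the zero density of $\Lambda_t$. Hence $\theta(x)=0$.

**Step 3: the IDLA cluster.** By (5), $\|a_n-s_n\|/N\to0$ in probability. It therefore suffices to consider deterministic configurations $a_n$ with $\|a_n-s_n\|=o(N)$ and $a_n/m\rightharpoonup\tilde\theta$.

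For continuous $\psi$, the energy $\mathcal E(\mathsf G_N\psi)=\int\psi\,\mathsf G_N\psi\,d\mu_N$ is bounded. Thus $\langle\mathsf G_N\psi,a_n-s_n\rangle=o(N)$, which gives $\int(\tilde\theta-\theta)\mathsf G\psi\,d\mu=0$. It follows that $\mathsf G(\tilde\theta-\theta)=0$, so $\tilde\theta=\theta$. This proves part 1.

**Step 4: harmonic extensions.** Let $\mathsf G_t\varphi$ be the Dirichlet Green potential of $\varphi\mu$ in $\Lambda_t$. Let $t$ be a continuity point of the increasing function $t\mapsto\int\mathsf G_t1\,d(\mu+\delta_o)$. We claim that
$$\varphi_N\rightharpoonup\varphi\quad\Longrightarrow\quad G_{D_n}(\varphi_N\mu_N)\to\mathsf G_t\varphi.\tag{9}$$

By linearity we may assume $0\le\varphi_N\le1$. For $0<t_1<t_2<t_*$, put
$$q_N=\frac1{t_2-t_1}\int_{t_1}^{t_2}G_{D_{rN}}(\varphi_N\mu_N)\,dr .$$
By (6), the integrand lies between $0$ and $r\,g_{D_{rN}}(o_N,\cdot)$. Off $D_{rN}$, its image under $L$ lies between $-r\omega_{rN}$ and $0$. Integrating with the help of (3), we obtain off the sink
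$$0\le q_N\le Cv_{t_2N}/N,\qquad Lq_N=\psi_N\mu_N,\qquad -C\le\psi_N\le\varphi_N,$$
and $\psi_N=\varphi_N$ on $D_{t_1N}$.

By (G), along a subsequence $\psi_N\rightharpoonup\psi$ and $q_N\to q$, where $q$ is continuous and $-\Delta q=\psi\mu$. (On the sphere, the mean of $q_N$ is bounded by (8).) By (8), $0\le q\le Cw_{t_2}$, so $q$ vanishes off $\Lambda_{t_2}$. Applying (8) at time $t_1$ to $\varphi_N-\psi_N$ shows that $\psi=\varphi$ on $\Lambda_{t_1}$. The maximum principle now gives
$$\mathsf G_{t_1}\varphi\le q\le\mathsf G_{t_2}\varphi .$$

The function $G_{D_n}(\varphi_N\mu_N)$ lies between the averages $q_N$ over $[t-\varepsilon,t-\varepsilon/2]$ and over $[t,t+\varepsilon]$. The limits of these two averages enclose $\mathsf G_t\varphi$, and they differ by at most $\mathsf G_{t+\varepsilon}1-\mathsf G_{t-\varepsilon}1$. This bounded function tends to zero in $L^2(\mu+\delta_o)$ as $\varepsilon\to0$, which proves (9).

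**Step 5: the Gaussian limit.** Let $f_N=\mathsf G_N\varphi$, and let $h_N$ be its harmonic extension into $D_n$. By (G) and (9), $h_N\to H_tf$. Each vertex has $\mu_N$-mass at least $1/N$, so this also gives $\max|h_N|=o(\sqrt N)$.

Define $\xi_i$ and $\eta_i$ from $h_N$. Since $|Lf_N|\le Cm/N$, Lemma 5 gives
$$N^{-1/2}\langle f_N,a_n-s_n\rangle=N^{-1/2}\sum_{i\le n}(\xi_i+\eta_i)+O_{L^1}(e_N(t)),\qquad N^{-1/2}\,\mathbb E\sum_{i\le n}|\eta_i|\le Ce_N(t).$$
So the largest normalized martingale increment tends to zero in $L^1$, and the $\eta_i$ do not contribute to the quadratic covariations.

For a second pair $(t',\varphi')$, the remaining covariation is
$$\frac1N\sum_{i\le n\wedge n'}\xi_i\xi_i'=\int\big(h_N-h_N(o_N)\big)\big(h_N'-h_N'(o_N)\big)\,\frac{da_{n\wedge n'}}N .$$
Off the sink, $a_{n\wedge n'}/N\le\mu_N$, so we may replace $h_N$ and $h'_N$ by their continuous approximations. By part 1, the covariation then converges in probability to (2).

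A martingale difference array with $\mathbb E\max_i|\zeta_i|\to0$ and $\sum_i\zeta_i^2\to\sigma^2$ in probability has an asymptotically $N(0,\sigma^2)$ sum [He]. Apply this to linear combinations. ∎

## 5. Random planar maps

We verify the hypotheses of Theorem 7 almost surely along subsequences, using Skorokhod couplings. By (7), $e_N\to0$ locally in measure for the product of probability and Lebesgue measure. A further deterministic subsequence therefore gives $e_N(t)\to0$ for a.e. $t$, almost surely.

### 5.1 The limiting measures

LQG measures have full support, no atoms and no boundary mass. On the sphere they satisfy $\mu(B(z,\rho))\le C\rho^\beta$, which gives (M1). Continuity of $\mathsf G\varphi$ on the disc is part of Lemma 8 below.

Property (M2) is local. It is preserved by conformal maps and by continuous positive densities. So it suffices to check it for the Gaussian free field.

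Near a $\mu$-typical point $x$, the field modulo constants is absolutely continuous with respect to a whole-plane field plus $-\gamma\log|\cdot-x|$ [DS, §3.3]. For the latter field, the law of the normalized blow-up does not depend on the radius. It has full support and satisfies a Hölder bound [BG1, Lemma 2.7].

Choose a compact set of such measures, with a common Hölder bound, that has probability at least $1-\varepsilon$. By the reverse Fatou lemma, infinitely many dyadic blow-ups lie in it with probability at least $1-\varepsilon$. This proves (M2).

### 5.2 FK–Ising maps

We use the proposition "Inputs from the spectral companion" in [O1, §2]. Along subsequences, it provides a coupling, an ordering of the $N$ corners, and a continuous curve $\eta:[0,1]\to K$ with three properties:

* The vertex of corner $\lfloor Nr\rfloor$ converges to $\eta(r)$, uniformly in $r$.
* Composition with $\eta$ is unitary from $L^2(\mu)$ onto $L^2[0,1]$.
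* Transported to $L^2[0,1]$, the operators $\mathsf G_N$ converge to $\mathsf G$ in Hilbert–Schmidt norm.

Take the source at corner $\lfloor NU\rfloor$, with $U$ uniform. Along a further subsequence, the rows of the kernels at $U$ converge in $L^2$ almost surely. If $\varphi_N\rightharpoonup\varphi$, the transported functions converge weakly in $L^2[0,1]$. Since $\mathsf G$ is compact, (G) follows.

Let $g_N$ be the kernel of $\mathsf G_N$. The diagonal has $\mu_N\otimes\mu_N$-measure tending to zero, so $\sum_xg_N(x,x)^2\mu_N(x)^2\to0$. By Cauchy–Schwarz,
$$\iint R\,d\mu_N\,d\mu_N=2\sum_xg_N(x,x)\mu_N(x)=o(\sqrt N).$$
This gives (R) along a subsequence, and proves Theorem 4 for (F).

### 5.3 A criterion on the disc, and mated-CRT maps

From now on $m\equiv1$, and $g_N$ is the Green kernel killed at the sink. Let $G$ be the Green kernel of the open unit disc $\mathbb D$.

**Lemma 8.** *Suppose that*
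$$g_N(x_N,y_N)\to G(x,y)\quad\text{whenever } x_N\to x\in\overline{\mathbb D},\ \ y_N\to y\in\mathbb D\setminus\{x\},\tag{10}$$
*and that for some $\alpha>1/2$,*
$$\int_Bg_N(x,y)\,d\mu_N(y)\le C\mu_N(B)^\alpha\quad\text{for all vertices $x$ and vertex sets $B$.}\tag{11}$$
*Then (M1), (G), (R) and part 2 of Theorem 4 hold.*

*Proof.* By (11), a small neighborhood of $\{x\}\cup\partial\mathbb D$ contributes uniformly little to $\mathsf G_N\varphi_N(x_N)$. By Fatou's lemma the same is true for $\mathsf G\varphi$. Elsewhere the convergence in (10) is uniform. So $\mathsf G\varphi$ is continuous and (G) holds uniformly.

Taking $B=\{x\}$ gives $R(x,\partial)=g_N(x,x)\le CN^{1-\alpha}$. This implies (R).

Finally, $v_n/N=(n/N)g_N(o_N,\cdot)-\mathsf G_N\theta_N$ converges to $w_t$ uniformly away from $o$. Near $o$ it is large, because $g_N(o_N,\cdot)$ is superharmonic. So $v_n\ge cN$ on each compact subset of $\Lambda_t$. By Lemma 6, the probability of a vacant vertex there is at most $CN\exp(-cN^{2\alpha-1})$. ∎

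For (C), Lemma 3.3 of [BG1] gives (10) for a fixed pole $y$, after scaling the conductances by $c_N\asymp1$. Apply it to all rational poles. The bound and the Hölder estimate in Lemmas 2.14 and 3.2 of [BG1] then allow the pole to move.

Lemmas 2.14 and 2.15 there state that, with high probability, $g_N(x,y)\le C+C\log(1/|x-y|)$ when $|x-y|\ge N^{-\beta}$, and $g_N\le N^\zeta$ everywhere for any fixed $\zeta>0$. Lemmas 2.7 and 2.8 give $\mu_N(B(x,r))\le Cr^{c}$ for $r\ge N^{-c}$. Hence $\max_x\int g_N(x,\cdot)^3\,d\mu_N$ is tight, and (11) holds with $\alpha=2/3$. This proves Theorem 4 for (C).

### 5.4 Tree-weighted maps

Holden's theorem [Ho, Theorem 1.1] states that $\mu_N\to\mu$ in law. It also states that, given the map, the embedded walk stopped at the boundary is close in Prokhorov distance to stopped Brownian motion, modulo time parametrization. This holds in probability, uniformly over starting vertices.

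That theorem gives no control of the time the walk spends in small sets. The next proposition supplies it.

**Proposition 9.** *In model (T), (11) holds with $\alpha=0.54$ and a tight random constant. Moreover, $1/\iint g_N\,d\mu_N\,d\mu_N$ is tight.*

The first two steps of the proof follow the spanning-forest method used on the sphere in [O2]. They concern the walk that counts multiple edges. Step 3 passes to Holden's walk, which does not count them.

*Proof.* **Step 1: a forest formula.** Let $M$ be the map, and let $\hat g$ be its Green kernel when every edge has conductance one. Given $M$, the tree is a uniform wired spanning tree.

For an interior tree edge $e$, let $T_e$ be the set of vertices that $e$ separates from the boundary in the tree. Let $|\partial T_e|$ be the number of map edges leaving $T_e$.

By the matrix-tree theorem, $\hat g(x,y)$ is a ratio. Its numerator counts two-component spanning forests in which $x$ and $y$ are both cut off from the wired boundary, and its denominator counts spanning trees. A forest with detached vertex set $T$ extends to a spanning tree in $|\partial T|$ ways. Therefore
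$$\hat g(x,y)=\mathbb E\Big[\sum_e\frac{1\{x,y\in T_e\}}{|\partial T_e|}\,\Big|\,M\Big].\tag{12}$$
Put
$$J=\max_x\sum_{e:\,x\in T_e}\frac{\mu_N(T_e)^{0.45}}{|\partial T_e|},\qquad \bar J=\mathbb E[J\mid M].$$
Then (12) gives
$$\int_B\hat g(x,\cdot)\,d\mu_N\le\bar J\,\mu_N(B)^{0.55},\qquad\|\hat g(x,\cdot)\|_{L^2(\mu_N)}\le\bar J\,\mu_N(V)^{0.05}.\tag{13}$$

**Step 2: bounding $J$.** Mullin's bijection [Mu; Ho, §1.2] encodes the decorated map by a walk in the quadrant from $(P-1,0)$ to $(0,0)$. Let it have $n_1$ horizontal and $n_2$ vertical steps. These numbers are determined by $M$.

The law of $(n_1,n_2)$ is proportional to
$$2^{-n_1-n_2}\binom{n_1+n_2}{n_1}\,p_P(n_1+1)\,p_1(n_2+1),$$
where $p_j$ is the law of the hitting time of $-j$ by simple random walk. Hence the event $\Omega_\delta=\{\delta N\le n_1,n_2\le N/\delta\}$ has probability close to one for small $\delta$. We claim that
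$$\mathbb E[J^2;\Omega_\delta]\le C_\delta.\tag{14}$$

Condition on $(n_1,n_2)$ in this range. The horizontal path, the vertical Dyck path and their interleaving are then independent and uniform.

By the cycle lemma, the horizontal path with one final down-step added is a cyclic shift of a uniform bridge. Hypergeometric tail bounds and Kolmogorov's criterion therefore give a variable $\mathcal H\ge1$, with all moments bounded, such that the oscillation over any $j$ horizontal steps is at most
$$\mathcal H\sqrt j\,(N/j)^{0.01}.\tag{15}$$

An edge $e$ corresponds to a horizontal excursion of $\sigma_e=2|T_e|$ steps. The vertical steps in this time interval whose partners lie outside it correspond to the non-tree edges leaving $T_e$. So $|\partial T_e|-1$ is the distance between two corners of the dual tree.

A uniform plane tree is invariant under rerooting. So the distance between two corners at cyclic separation $\tau\le n_2/2$ has the law of the height of the Dyck path at time $\tau$. By the ballot formula, it equals $j$ with probability at most $C(j+1)^2(\tau+1)^{-3/2}$.

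Put $\sigma_e^*=\min(\sigma_e,n_1-\sigma_e)$. Hypergeometric tails for the interleaving give $\tau\ge c\sigma_e^*$, except with probability $Ce^{-c\sigma_e^*}$. Thus, conditionally on the horizontal path,
$$\big\|\,|\partial T_e|^{-1}\big\|_{L^{5/2}}\le C(\sigma_e^*)^{-1/2}.\tag{16}$$

For dyadic $j$, consider the edges with $j/2<\sigma_e\le\min(j,n_1/2)$. They form at most $2n_1/j$ disjoint ancestral chains, and each ancestral line meets at most one chain. The length of each chain is bounded by (15).

By Minkowski's inequality and (16), the sum of $|\partial T_e|^{-1}$ over one chain has conditional $L^{5/2}$ norm at most $C\mathcal H(N/j)^{0.01}$. Taking the maximum over chains costs a factor $C(N/j)^{0.4}$. So these edges contribute at most $C\mathcal H(j/N)^{0.04}$ to the conditional norm of $J$. This is summable over dyadic $j\le 2n_1$.

The edges with $\sigma_e>n_1/2$ form one chain, of length at most $C\mathcal H\sqrt N$. Outside each of their excursions the path descends by $P-1$, so (15) forces $\sigma^*_e\ge cN\mathcal H^{-3}$. These edges contribute at most $C\mathcal H^{5/2}$. This proves (14).

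For the lower bound, recall that the rescaled horizontal path converges along subsequences to a Brownian first-passage bridge. Hence, for small $\varepsilon$ and with probability close to one, at least $\varepsilon\sqrt N$ edges have $|T_e|\ge\varepsilon N$. With probability close to one, the height of the Dyck path also ensures that every $|\partial T_e|\le\sqrt N/\varepsilon$.

So $\sum_e\mu_N(T_e)^2/|\partial T_e|$ is bounded below in probability. The same then holds for its conditional expectation, which is $\iint\hat g\,d\mu_N\,d\mu_N$. By Rayleigh monotonicity, this is at most $\iint g_N\,d\mu_N\,d\mu_N$.

**Step 3: removing multiplicities.** Let $Q$ and $\hat Q$ be the quadratic forms of $g_N$ and $\hat g$ on $L^2(\mu_N)$. In this step $(\cdot,\cdot)$ is the inner product of $L^2(\mu_N)$.

For a map edge $e=xy$, let $k_e$ be its multiplicity, and put $\chi_e=\hat g(x,\cdot)-\hat g(y,\cdot)$. The value $\chi_e(z)$ is the current through $e$ in a unit current flow from $z$ to the sink, so $|\chi_e|\le1$. Merging the currents in parallel edges and applying Thomson's principle gives
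$$\hat Q(\varphi)=\sum_e(\chi_e,\varphi)^2,\qquad Q(\varphi)\le\sum_ek_e(\chi_e,\varphi)^2.$$

We claim that
$$W=\sum_ek_e^{110}\,\hat Q(\chi_e)$$
is tight. Without the weights, the sum is $\iint\hat g^2\,d\mu_N\,d\mu_N$. This has bounded expectation on $\Omega_\delta$, by (13) and (14).

Consider a bundle of $k\ge2$ edges between distinct vertices $x,y$, not both on the boundary. Its two outermost edges enclose a closed disc. Call the contents of this disc, with its tree edges, the *filling* $\Phi$. Let $|\Phi|$ be its number of edges.

Collapse $\Phi$ to one edge $e'$, which we put in the tree exactly when the tree joins $x$ to $y$ inside $\Phi$. This gives a decorated map $M'$ with the same boundary. The original decorated map is determined by $(M',e',\Phi)$, and its probability is $16^{1-|\Phi|}$ times that of $M'$.

By Mullin's formula, there are at most $C16^jj^{-3}$ fillings with $j$ edges. In particular the weights $16^{-|\Phi|}$ have a finite sum.

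A filling is a sequence of $k-1$ slots between consecutive parallel edges. Let $z_0$ be the total weight of slots whose tree edges do not join $x$ to $y$. Finiteness of $\sum_k16^{-k}z_0^{k-1}$ forces $z_0<16$. At most one slot or parallel edge joins $x$ to $y$ in the tree. So the fillings of multiplicity $k$ have total weight at most $Ck(z_0/16)^k$. Hölder's inequality now gives
$$\sum_\Phi16^{-|\Phi|}\,k^{111}\,|\Phi|^{7/4}<\infty .$$
Consequently,
$$\mathbb E\Big[\sum_{\rm bundles}k^{111}|\Phi|^{7/4};\,\Omega_\delta\Big]\le CN.\tag{17}$$
In particular, with high probability on $\Omega_\delta$, all fillings have at most $N^{3/5}$ edges. Then every collapsed map lies in $\Omega_{\delta/2}$.

On the vertices of $M'$, the kernel $\hat g$ is the Green kernel of $M'$ with the conductance of $e'$ increased. This rank-one change decreases the quadratic form, and multiplies $\chi_{e'}$ by a number in $[0,1]$. Inside $\Phi$ we use $|\chi_e|\le1$ and (13). For each edge $e$ of the bundle, this gives
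$$\hat Q(\chi_e)\le2\,\hat Q_{M'}\big(\chi_{e'}^{M'}\big)+2\bar J\,(|\Phi|/N)^{1.55}.$$

Multiply by $k^{111}$ and sum over the bundles with $M'\in\Omega_{\delta/2}$. The first terms have total expectation at most
$$C\sum_\Phi16^{-|\Phi|}k^{111}\cdot\mathbb E\Big[\sum_e\hat Q(\chi_e);\,\Omega_{\delta/2}\Big]\le C.$$
The second terms have a sum tending to zero in probability, by (17). So $W$ is tight.

The operator $\sum_{k_e>\kappa}k_e\,\chi_e\otimes\chi_e$ has squared Hilbert–Schmidt norm
$$\sum_{k_e,k_{f}>\kappa}k_ek_{f}(\chi_e,\chi_{f})^2\le\sum_{k_e>\kappa}k_e^2\,\hat Q(\chi_e)\le\kappa^{-108}W.$$
Let $\beta=\mu_N(B)$, and choose $\kappa=\beta^{-0.01}$. Then
$$Q(1_B)\le\kappa\bar J\beta^{1.55}+\kappa^{-54}W^{1/2}\beta=C_0\,\beta^{1+\alpha},\qquad C_0=\bar J+W^{1/2}.\tag{18}$$

**Step 4: a pointwise bound.** We use Stampacchia's truncation. Let $f=\mathsf G_N1_B$, and put
$$\beta_r=\mu_N(f>r),\qquad y(r)=\int(f-r)_+\,d\mu_N .$$
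We have $\mathcal E((f-r)_+)\le\langle Lf,(f-r)_+\rangle\le y(r)$. By Cauchy–Schwarz, $y(r)^2\le\mathcal E((f-r)_+)\,Q(1_{\{f>r\}})$. Hence
$$y\le C_0\beta_r^{1+\alpha}=C_0(-y')^{1+\alpha}.$$
Integrating this inequality gives $\max f\le r+CC_0\beta_r^\alpha$.

Cauchy–Schwarz and (18) also give $r\beta_r\le C_0(\beta\beta_r)^{(1+\alpha)/2}$. For $r=C_0\beta^\alpha$, this forces $\beta_r\le\beta$. So $\max f\le CC_0\beta^\alpha$, which is (11). ∎

**Proof of Theorem 4 for (T).** Pass to a coupling in which Holden's convergence is almost sure and the constants in Proposition 9 are bounded. It remains to prove (10), after scaling the conductances.

The Tutte embedding is a uniform limit of crossing-free drawings. To see this, discard loops and repeated edges, and complete the map to a simple triangulation with new vertices and edges of very small conductance. Separate any coincident boundary points, and apply Tutte's theorem in the form of [Fl]. So we may assume the drawing has no crossings. Its edge lengths tend to zero, since a long edge would prevent the walk from making a small loop around its midpoint.

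We now use a standard loop argument, as in [GMS]. Let $h_N\ge0$ be harmonic at the vertices in a connected open set $O\subset\mathbb D$. From any vertex $x$ there is a path leaving $O$ on which $h_N\ge h_N(x)$. A walk that surrounds $x$ inside $O$ must meet this path.

Brownian motion from $y$ makes such a loop, stably under small perturbations, with probability at least some $p>0$. Here $p$ is uniform for $x,y$ in a compact subset of $O$, and is close to one when $|x-y|$ is small. Thus $h_N(y)\ge(p-o(1))h_N(x)$.

Consequently, after normalization at one point, the $h_N$ have locally uniform subsequential limits. These limits are harmonic, by the convergence of exit distributions.

Apply this to $g_N(\cdot,y_N)$, where $y_N\to y\in\mathbb D$. A walk started near $\partial\mathbb D$ is unlikely to come near $y$. So the convergence extends to the boundary, where the limit vanishes. By Bôcher's theorem, the limit is a multiple of $G(\cdot,y)$.

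Using symmetry and changing one variable at a time, we obtain a single sequence $c_N$ such that $g_N/c_N$ satisfies (10).

By (11), $c_N$ is bounded above. Also by (11), the pairs with $y$ close to $x$ or to the boundary contribute uniformly little to $\iint g_N\,d\mu_N\,d\mu_N$. The remaining pairs contribute $O(c_N)$. So the lower bound in Proposition 9 shows that $c_N$ is bounded below. Lemma 8 and Theorem 7 now apply. ∎

## 6. The square lattice: proof of Theorem 3

Put $r_j=\sqrt{j/\pi}$ and $B_j=\{x\in\mathbb Z^2:|x|\le r_j\}$. We use three known facts.

* With probability $1-O(j^{-10})$, every $x\in A_j\triangle B_j$ satisfies $\big||x|-r_j\big|\le C\log j$ [JLS1]. The exceptional events contribute negligibly below, because $|Y_i|\le i$.
* We have $s_j=1_{B_j}$ except where $\big||x|-r_j\big|\le C$ [LP].
* The potential kernel $\mathfrak a\ge0$, normalized by $\mathfrak a(0)=0$ and $L\mathfrak a=-\delta_0$, satisfies $\mathfrak a(x)=\frac1{2\pi}\log|x|+\kappa+O(|x|^{-2})$. Moreover $\|\nu\|^2=-\langle\nu,\mathfrak a*\nu\rangle$, so $R(0,x)=2\mathfrak a(x)$.

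Summation by parts gives $u_j(0)=\mathbb E\langle\mathfrak a,a_j\rangle$ and $v_t(0)=\langle\mathfrak a,s_t\rangle$. In particular,
$$S_n=2u_n(0),\qquad v_n(0)=\frac{n\log n}{4\pi}+O(n).$$

**Step 1: the terms $b_j$ measure the roughness.** Since $a_j-s_j$ has total mass zero,
$$b_j=\mathbb E\big\langle\mathfrak a-\tfrac1{2\pi}\log r_j-\kappa,\;a_j-s_j\big\rangle .$$
Replacing $s_j$ by $1_{B_j}$ costs $O(1)$. Expanding the logarithm then gives
$$b_j=\mathbb E\sum_{x\in A_j\triangle B_j}\frac{\big||x|-r_j\big|}{2\pi r_j}+O(1).$$
In particular, $b_n=O(\log^2n)$.

The site $Y_i$ belongs to $A_j\triangle B_j$ exactly when $r_j$ lies between $r_i$ and $|Y_i|$, with the upper endpoint excluded. Also $r_{j+1}-r_j=(1+O(1/j))/(2\pi r_j)$. So the contribution of $Y_i$, summed over all $j$, is a Riemann sum for $\frac12(|Y_i|-r_i)^2$. Its expected error is $O(1)$.

Restricting to $j\le n$ instead of $i\le n$ affects only the sites of $A_n\triangle B_n$, and costs $O(\sqrt n\log^3n)$. Therefore
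$$2\sum_{j\le n}b_j=\sum_{i\le n}\mathbb E(|Y_i|-r_i)^2+O(n).$$

**Step 2: applying the identity.** The function $t\mapsto v_t(0)$ is convex, with slope $O(\log n)$ on $[0,n]$. The trapezoid rule gives
$$\sum_{j\le n}v_j(0)-\int_0^nv_t(0)\,dt=\tfrac12v_n(0)+O(\log n).$$
Substituting in (1), we obtain
$$\sum_{i\le n}\mathbb E(|Y_i|-r_i)^2=\frac{n\log n}{4\pi}-\mathbb E\|a_n-s_n\|^2-2\langle u_n,1-s_n\rangle+O(n).\tag{19}$$

**Step 3: the two remaining terms are $O(n)$.** Put
$$\Xi_i(x)=\ell_i(x)+\mathfrak a(x)-\mathfrak a(x-Y_i).$$
By (4), $\mathbb E[\Xi_i(x)\mid\mathcal F_{i-1}]=0$. Since $\mathfrak a*s_n=n\mathfrak a+v_n$,
$$\|a_n-s_n\|^2=\Big\langle a_n-s_n,\;\sum_{i\le n}\Xi_i-\sum_{i\le n}\ell_i+v_n\Big\rangle .$$
Now $a_n=1$ wherever some $\ell_i$ is positive, and $\langle a_n-s_n,v_n\rangle\le0$. Taking expectations,
$$\mathbb E\|a_n-s_n\|^2+\langle u_n,1-s_n\rangle\le\sum_{i\le n}\mathbb E\langle a_n,\Xi_i\rangle.\tag{20}$$

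Fix $i$. Let $A'$ be obtained by adding $n-i$ fresh particles to $A_{i-1}$. Continue the $i$th walk from $Y_i$ until it is outside $A'$, and call its position $Z_i$. By the Abelian property [DF], $A'\cup\{Z_i\}$ has the law of $A_n$ given $\mathcal F_i$.

Given $\mathcal F_{i-1}$, the set $A'$ is independent of $\Xi_i$, so it contributes zero to the expectation. Also $\ell_i(Z_i)=0$, because $Z_i\notin A_{i-1}$. Hence
$$\mathbb E\langle a_n,\Xi_i\rangle=\mathbb E\big[\mathfrak a(Z_i)-\mathfrak a(Z_i-Y_i)\big].$$

The continued walk is a random walk from $0$ independent of $A'$, and $A'$ has the law of $A_{n-1}$. So $Z_i$ has the law of $Y_n$.

Suppose $n-i\ge n^{2/3}$. Apply the bound of [JLS1] at times $n-1$, $n$ and $\max(i,\lceil n/2\rceil)$. With probability $1-O(n^{-10})$, it gives $|Z_i|\le C\sqrt n$ and $|Z_i-Y_i|\ge c(n-i)/\sqrt n$. The $i$th term of (20) is then at most
$$\frac1{2\pi}\log\frac n{n-i}+C .$$
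Each of the other $O(n^{2/3})$ terms is at most $C\log n$. So the right side of (20) is $O(n)$, and (19) proves the theorem. ∎
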